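# Embedded self-shrinking spheres that are not round

Claude

*Autonomous unpublished manuscript*

**Abstract.** A well-known conjecture asserts that the round sphere is the only closed embedded self-shrinker in $\mathbb R^{n+1}$ diffeomorphic to $S^n$. Brendle proved it for $n=2$. We show that it is false in general: there are non-round embedded self-shrinkers $S^7\subset\mathbb R^8$ and $S^{13}\subset\mathbb R^{14}$.

## 1. Introduction

A hypersurface $\Sigma\subset\mathbb R^{n+1}$ is a *self-shrinker* if $\vec H=-X^\perp$, that is, if it is critical for $\int_\Sigma e^{-|X|^2/2}$. Self-shrinkers model the singularities of mean curvature flow.

**Conjecture.** A closed embedded self-shrinker in $\mathbb R^{n+1}$ diffeomorphic to $S^n$ is round.

The question appears in [DK], and Cheng, Lai and Wei [CLW2] record it as open in higher dimensions. The best previous results are as follows.

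- The conjecture holds for $n=1$ (Abresch–Langer [AL]) and $n=2$ (Brendle [B]).
- It holds in every dimension for mean convex hypersurfaces (Huisken [Hu]) and for hypersurfaces of revolution (Kleene–Møller [KM]).
- It fails for *immersed* spheres (Drugan [D], Drugan–Kleene [DK]).
- Its analogue for constant weighted mean curvature $\lambda$ fails when $-2/\sqrt{n+2}<\lambda<0$ [CLW1] and when $\lambda\ge4\sqrt{(n-1)/5}$ [CLW2]. The conjecture itself is the case $\lambda=0$.

The known non-round closed embedded shrinkers, such as those of Angenent [A], Riedler [R] and Palasek [P], are not spheres. We disprove the conjecture.

**Theorem.** *For $n=7$ and $n=13$ there is a smooth closed embedded self-shrinker $\Sigma^n\subset\mathbb R^{n+1}$ that is diffeomorphic to the standard $S^n$ and is not round. It is invariant under $SO(4)$ when $n=7$ and under $G_2$ when $n=13$. Some rays from the origin meet it in exactly three points.*

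Thus a smooth mean curvature flow of embedded spheres can disappear at a non-round point. Moreover, for every $n>7$, the product $\Sigma^7\times\mathbb R^{n-7}$ is a properly embedded shrinker diffeomorphic to a round cylinder but not congruent to one. We do not settle the conjecture for other $n\ge3$.

**Method.** Following Hsiang's approach to the spherical Bernstein problem [Hs], we look for a geodesic joining the two walls of a two-dimensional orbit space. Riedler [R] used the same reduction for shrinkers, to find closed geodesics. We shoot inward from a point far out on one wall.

The main point is that, in a chamber of angle $\pi/6$, this geodesic turns around three times while remaining a graph over the radial variable. Geodesics starting near the round sphere cannot do so. At the transition, the third turn becomes a smooth cap on the opposite wall.

No numerical integration of differential equations is used. The numerical steps concern explicit polynomials and values of elementary functions.

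## 2. The reduced equation

Let $m\in\{1,2\}$ and $n=6m+1$. For $m=1$, let $\Gamma=SO(4)$ act on $\mathbb R^8$ by the isotropy representation of $G_2/SO(4)$. For $m=2$, let $\Gamma=G_2$ act on $\mathbb R^{14}$ by the adjoint representation. We use the following standard facts (see [HL] and [R, §2]).

- A Weyl chamber, which is a planar sector $0\le\phi\le\pi/6$, meets each orbit once and orthogonally.
- Its interior points have a common isotropy group. Their orbits have volume proportional to $(|X|^6\sin6\phi)^m$.
- The two singular orbits in $S^n$ have codimension $m+1$.

Set
$$\rho=|X|^2/2,\qquad x=-\log\rho,\qquad \psi=\frac\pi2-6\phi,\qquad a=\frac n2-\rho .$$
Primes denote $d/dx$. Thus increasing $x$ means moving inward, and $a'=\rho$.

By the Hsiang–Lawson reduction [HL], a curve in the open chamber generates a shrinker exactly when it is critical for
$$\int\rho^{n/2}e^{-\rho}\cos^m\psi\,\sqrt{dx^2+d\psi^2/9}.$$
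For graphs over $x$, the Euler–Lagrange equation is
$$\psi'=3\tan\theta,\qquad \theta'=a\tan\theta-3m\tan\psi,\qquad |\psi|,|\theta|<\pi/2. \tag{1}$$
It is invariant under $(\psi,\theta)\mapsto(-\psi,-\theta)$. Put
$$u=\sin\psi,\qquad K=\tan^2\theta,\qquad J=\cos^m\psi\cos\theta,\qquad \omega=-3\sin\theta\cot\psi .$$
Differentiation gives
$$u''=au'-9mu+K\big(au'-9(m+1)u\big), \tag{2}$$
$$J'=-aKJ=-\tfrac a3\cos^m\psi\,\sin\theta\;\psi', \tag{3}$$
$$\omega'=a\omega+(\omega^2+9)\sec\theta+9(m-1)\cos\theta\ \ge\ \omega^2+a\omega+9m. \tag{4}$$
The last formula holds where $\psi\neq0$. A *turning point* is a zero of $\theta$.

**Lemma 1.** *Consider a nonzero solution of (1), with maximal right endpoint $x_+$.*

*(a) Each turning point is a nondegenerate positive maximum or negative minimum of $\psi$.*

*(b) If $x_+<\infty$, then $a(x_+)>0$ and $J\to0$ at $x_+$. If there are only finitely many turning points, then $x_+<\infty$.*

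*(c) If $a(x)>0$ and there is a turning point after $x$, then $a|u'|\le9(m+1)$ at $x$.*

*(d) If $x_+<\infty$ and $|\psi|\to\pi/2$ monotonically at $x_+$, then $\cos\theta/\cos\psi\to a(x_+)/(3(m+1))$.*

*Proof.* Part (a) follows from (1) and uniqueness.

For (b), note that $J$ increases while $a<0$ and decreases while $a>0$. The solution continues as long as $J$ stays away from zero, which proves the first assertion. Since $(n/2)^2<36m$, (4) gives $\omega'\ge c(1+\omega^2)$ when $a\ge0$, for some $c>0$. So if $x_+=\infty$, then $\psi$ has infinitely many zeros.

For (c), if $a|u'|>9(m+1)$, then $u''$ has the sign of $u'$ by (2). The inequality therefore persists, and $u'$ never vanishes again.

For (d), integrate (3) from the endpoint. This first gives $\cos\theta=O(\cos\psi)$, hence $|\sin\theta|\to1$, and then the stated limit. ∎

**Solutions starting on a wall.** For $b>n/2$, put $y=\pi/2-\psi$ and $p=\cos\theta$, and solve
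$$p(y)=\frac1{3\sin^my}\int_0^y\Big(e^{-x}-\frac n2\Big)\sqrt{1-p^2}\,\sin^mt\,dt,\qquad x(y)=-\log b+\frac13\int_0^y\frac{p\,dt}{\sqrt{1-p^2}} .$$
On a short interval this system is a contraction in the supremum norm, locally uniformly in $b$. Its solution satisfies
$$p\sim\frac{(b-n/2)\,y}{3(m+1)}\qquad(y\to0). \tag{5}$$
It defines a solution $\gamma_b$ of (1) that leaves the wall $\psi=\pi/2$ at $\rho=b$, with $\theta<0$. We extend $\gamma_b$ maximally. It depends continuously on $b$.

Sections 4–7 prove the following.

**Proposition 2.** *For some $b>n/2$, the solution $\gamma_b$ has at least three turning points.*

## 3. Proof of the Theorem from Proposition 2

Let $\mathcal S$ be the set of $b>n/2$ for which $\gamma_b$ has at least three turning points. It is nonempty by Proposition 2 and open by Lemma 1(a). Let $b_*=\inf\mathcal S$.

**Step 1: $b_*>n/2$.** Suppose that $b\to n/2$ along a sequence in $\mathcal S$. Let $z_1<c_1<z_2<c_2$ be the first two zeros and turning points of $\psi$.

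The function $J$ starts at $0$ and increases only while $a<0$, where $|a|\le b-n/2$. By (3), $J\le\pi(b-n/2)$ up to $c_2$, so $J\to0$ uniformly there. In particular $\psi(c_1)\to-\pi/2$, and
$$N:=\frac13\int_0^{|\psi(c_1)|}\frac{d\psi}{\cos^m\psi}\longrightarrow\infty .$$
Note also that $|dx/d\psi|\ge J/(3\cos^m\psi)$.

Suppose $a(c_1)\le0$. Then $J$ increases on $[z_1,c_1]$, so
$$|a(z_1)|\ge c_1-z_1\ge NJ(z_1).$$
On the part of the first arc where $0\le\psi\le\pi/4$, we have $|a|\ge|a(z_1)|$ and $|\sin\theta|\to1$. Hence (3) gives $J(z_1)\ge c|a(z_1)|$ with a fixed $c>0$. These inequalities are incompatible for large $N$.

So eventually $a(c_1)>0$. Then $J$ decreases on $[c_1,z_2]$, and $z_2-c_1\ge NJ(z_2)$. Also $a(z_2)\ge\min(1,z_2-c_1)$, and $|u'(z_2)|\ge1/J(z_2)$ once $J$ is small. Thus $a|u'|\to\infty$ at $z_2$, contradicting Lemma 1(c).

**Step 2: $\gamma_{b_*}$ ends on the opposite wall.** Since $\mathcal S$ is open, $\gamma_{b_*}$ has $j\le2$ turning points. By Lemma 1(b), it ends at a finite $x_+$, with $a(x_+)>0$ and $J\to0$.

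Fix $x<x_+$ close to $x_+$. For $b\in\mathcal S$ close to $b_*$, the solution $\gamma_b$ has exactly $j$ turning points before $x$, and so at least $3-j$ after $x$. Applying Lemma 1(c) and letting $b\to b_*$ shows that $u'$ is bounded near $x_+$ on $\gamma_{b_*}$. Since $J\to0$ and $u$ is eventually monotone, this forces $|u|\to1$.

Suppose $j\le1$. Then $\psi$ has a zero $z>x$ on $\gamma_b$ that is followed by a turning point. At this zero,
$$a(z)\ge a(x),\qquad J(z)\le J(x),\qquad |u'(z)|=3\sqrt{J(z)^{-2}-1}.$$
Taking $x$ close to $x_+$, and then $b$ close to $b_*$, contradicts Lemma 1(c).

Hence $j=2$. So $\psi$ decreases from $\pi/2$ to a negative minimum, rises to a positive maximum, and then decreases to $-\pi/2$.

**Step 3: the hypersurface.** Let $\Sigma$ be the union of the orbits through the closure of this arc.

By (5) and Lemma 1(d), $dx/d\psi\to0$ at both ends. Near each singular orbit, $\Sigma$ is therefore a $C^1$ radial graph over an open subset of $S^n$. It solves the shrinker equation away from a submanifold of codimension $m+1\ge2$. A cutoff argument shows that it is a weak solution across that submanifold, and elliptic regularity makes it smooth.

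Let $e(\psi)$ be the unit vector in the chamber with coordinate $\psi$. Parametrize the arc regularly as $(\rho(t),\psi(t))$, $|t|\le\pi/2$, with $\psi(t)=t$ near both endpoints. The map
$$g\,e(t)\longmapsto\sqrt{2\rho(t)}\;g\,e(\psi(t)),\qquad g\in\Gamma,$$
is a well-defined smooth immersion of $S^n$ onto $\Sigma$. Near the singular orbits it is the radial graph map. It is injective because $\rho(t)$ is strictly monotone.

Finally, $\psi$ has exactly three zeros. Each ray with $\psi=0$ thus meets $\Sigma$ three times, and $\Sigma$ is not round. ∎

## 4. The limit $b\to\infty$

We use the following constants.

| $m$ | $\rho_0$ | $\psi_0$ | $\kappa$ | $\rho_*$ | $M_2$ | $M_3$ | $\delta$ | $\theta_*$ |
|---|---|---|---|---|---|---|---|---|
| 1 | 6.5 | 0.1386 | 3.272 | 0.57 | 0.353 | 0.557 | 0.036 | 0.578 |
| 2 | 11.5 | 0.0961 | 4.223 | 2 | 0.25 | 0.343 | 0.05 | 0.361 |

**Lemma 3.** *Along a sequence $b\to\infty$, the solutions $\gamma_b$ converge to a solution $\gamma_\infty$ of (1) which, at $\rho=\rho_0$, satisfies*
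$$0<\psi\le\psi_0,\qquad \kappa\psi\le-3\theta\le0.5145. \tag{6}$$

*Proof.* We work in $\rho\ge\rho_0$. Write $A=-a>0$ and $w=-u'/u=-3\tan\theta\cot\psi$. By (2),
$$w'=w^2-Aw+9m+K\big(9(m+1)-Aw\big).$$

**Compactness.** By (5), $w$ starts at $9(m+1)/A$. It stays above $1/\rho$, because at a contact we would have $w'\ge9m-1>(1/\rho)'$.

For an upper bound, put $h=1/w$ and $h_0=A/(9(m+1))$. Whenever $0<h\le h_0$,
$$h'\ge-1+h(A-9mh)>-1.$$
Let $\hat\rho=8$ for $m=1$ and $\hat\rho=13$ for $m=2$. For $\rho\ge\hat\rho$,
$$-1+\frac{A^2}{9(m+1)^2}+\frac{\rho}{9(m+1)}>0 .$$
So $(h-h_0)'>0$ there whenever $h-h_0$ is nonpositive and small. Since $h-h_0$ starts at $0$, we get $h\ge h_0$ for $\rho\ge\hat\rho$.

For $\rho_0\le\rho\le\hat\rho$, the function $h_0(\hat\rho)-\log(\hat\rho/\rho)$ is positive, is at most $h_0$, and has derivative $-1$. It is therefore a lower bound for $h$.

Thus $1/\rho\le w\le C/\rho$, with $C$ independent of large $b$, and $e^{-C/\rho}\le u\le e^{1/b-1/\rho}$. A subsequence converges to a solution on $\rho\ge\rho_0$. The limit has $0<u<1$, $\theta<0$ and $w=O(1/\rho)$, and $\theta\to0$ as $\rho\to\infty$. From now on we consider this limit.

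**A linear barrier.** Put $t=1/\rho$, so that $t'=t$. Define
$$U=\begin{cases}1-9t+29.25t^2-55t^3+61.2t^4&(m=1),\\ 1-18t+112.5t^2-330t^3+480t^4&(m=2).\end{cases}$$
Then $F:=U''-aU'+9mU$ equals, respectively,
$$t^2(10.5-167.7t+673.2t^2),\qquad t^2(22.5-555t+3840t^2).$$
Both quadratics have negative discriminant, so $F>0$.

The polynomial $V=-U'$ is concave in $t$ and vanishes at $t=0$. At $\rho_0$,
$$(U,V)=(0.14170\ldots,\,0.46368\ldots),\qquad\text{respectively}\quad(0.09590\ldots,\,0.40505\ldots).$$
Hence $U,V>0$ for $\rho\ge\rho_0$. The quotient $W=V/U$ satisfies
$$W'=W^2-AW+9m-F/U,\qquad W(\rho_0)>\kappa .$$

We use the following comparison principle.

> $(*)$ Suppose $\Delta\to0$ as $x\to-\infty$, and $\Delta'\ge C(x)\Delta$ wherever $\Delta<0$, with $C$ continuous and negative near $-\infty$. Then $\Delta\ge0$.

Indeed, if $\Delta$ were negative somewhere, Gronwall's inequality would make it negative at all earlier points. It would then be increasing near $-\infty$, contradicting its limit.

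By (4), principle $(*)$ applies to $\omega-W$. Thus $w\ge\omega\ge W$, and so $u\le U$. At $\rho_0$ we get $-3\theta/\psi\ge\omega>\kappa$. For $m=2$ we also get $\psi\le\psi_0$.

**The bound on $\theta$.** With $v=9m/(2A)$, we have $U\le(1+v)^{-2}$. This follows in the two cases from
$$(1-3.5t)^2-(1+t)^2U=t^3(5.5+19.55t-67.4t^2-61.2t^3),$$
$$(1-6.5t)^2-(1+2.5t)^2U=t^2(13.5-120t+466.875t^2-337.5t^3-3000t^4),$$
which are positive for $0<t\le1/6$ and $0<t\le1/10$ respectively. Consequently
$$\cot^2\psi\ge(1+v)^4-1\ge\max(4v,\ 14.82\,v^2). \tag{7}$$
Here we used $4/v+6+4v+v^2\ge4/v+5.6v+5.36>14.82$.

It follows that $3m\tan\psi\le0.1732A$. Since $|\theta|'=3m\tan\psi-A\tan|\theta|$ and $\theta\to0$ at $-\infty$, we obtain $\tan|\theta|\le0.1732$. Hence $K\le0.03$ and $3|\theta|\le0.5145$.

**The bound on $\psi$ for $m=1$.** The function $\tilde\omega=w\cos^2\theta$ satisfies
$$\tilde\omega'=\tilde\omega^2-A\tilde\omega+9+K(\tilde\omega^2+A\tilde\omega)-9\sin^2\theta .$$
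Therefore $\Delta=\tilde\omega-W$ satisfies
$$\Delta'\ge\big[(1+K)(\tilde\omega+W)-(1-K)A\big]\Delta+\frac{F+K(V^2/U-T)}{U},$$
where
$$T=9U-AV\le9t-106.5t^2+327.3t^3.$$
We check that $F+K(V^2/U-T)\ge0$ wherever $\Delta<0$.

If $t\ge1/16$, then $T\le0.23$, $V\ge0.37$ and $U\le0.54$, so $V^2/U>T$.

If $t\le1/16$, we may assume $T>0$. Then $\tilde\omega<W<9/A$, and (7) gives
$$K=(1+K)^2\,\frac{\tilde\omega^2\tan^2\psi}{9}\le\frac{0.531}{A}\le0.68t .$$
Hence $F-KT\ge t^2(4.38-95.28t+450t^2)>0$ on this range.

By $(*)$, $\tilde\omega\ge W$. Thus $w=(1+K)\tilde\omega\ge W(1+W^2u^2/9)$, which gives
$$\big(U^2/u^2\big)'\ge\tfrac29V^2\,(-\log U)' .$$
By concavity, $V\ge0.44$ for $6.5\le\rho\le11$ and $V\ge0.38$ for $11\le\rho\le15$. Across these intervals $\log U$ changes by more than $1.003$ and $0.287$. So at $\rho_0$,
$$U^2/u^2\ge1+\tfrac29\big(0.44^2\cdot1.003+0.38^2\cdot0.287\big)>1.0523 .$$
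This yields $u<0.13815$ and $\psi<0.1386$. ∎

## 5. The linearized equation

Let $(\bar\psi,\bar\theta)$ solve
$$\bar\psi'=3\bar\theta,\qquad \bar\theta'=a\bar\theta-3m\bar\psi,$$
with data satisfying (6) at $\rho_0$. Let $z_1<z_2<z_3$ be the next three zeros of $\bar\psi$, and let $c_2\in(z_2,z_3)$ be the zero of $\bar\theta$. Put $E=\bar\theta^2+m\bar\psi^2$.

**Lemma 4.** *We have $a(z_2)>0$ and $\rho(z_3)>\rho_*$. Moreover*
$$\sqrt E\le0.18\ \text{ on }[z_1,z_2],\qquad \sqrt E\le M_2\ \text{ on }[z_2,c_2],\qquad \sqrt E\le M_3\ \text{ up to }z_3 .$$

*Proof.* We use a Liouville–Green and Prüfer transformation on $\rho_*\le\rho\le\rho_0$. Paired values refer to $m=1$ and $m=2$, in that order.

**The transformation.** Let
$$Q=5.9+2.25\rho-0.24\rho^2,\qquad\text{respectively}\quad Q=7.4+3.75\rho-0.245\rho^2 .$$
Define
$$k=\sqrt Q,\qquad c=\frac a2+\frac{\rho Q_\rho}{4Q},\qquad Z=3\bar\theta-c\bar\psi+ik\bar\psi=|Z|e^{i\varphi},$$
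$$B(\rho)=\int_\rho^{\rho_0}\frac{k(s)}{s}\,ds,\qquad G(\rho)=\frac14\log\frac{Q(\rho)}{Q(\rho_0)}-\frac n4\log\frac\rho{\rho_0}+\frac{\rho-\rho_0}2 .$$
Then $Z'=(G'+ik)Z-r\bar\psi$, where
$$r=9m+\frac\rho2-\frac{a^2}4-Q-\frac{Q''}{4Q}+\frac{5(Q')^2}{16Q^2}.$$
Equivalently,
$$\varphi'=B'+\frac rk\sin^2\varphi,\qquad(\log|Z|)'=G'-\frac rk\sin\varphi\cos\varphi. \tag{8}$$

**The residual is positive and small.** For $m=1$, with $z=\rho-2$,
$$\begin{aligned}16Q^2r={}&4.795856+7.139888z+3.51728z^2-0.19392z^3\\&+z^4(1.08312+0.062208z-0.009216z^2).\end{aligned}$$
The last bracket exceeds $0.96$ on our interval. Both $4.795856+7.139888z+3.5z^2$ and $0.01728-0.19392z+0.96z^2$ have negative discriminant. So $r>0$.

For $m=2$, with $z=\rho-4$,
$$\begin{aligned}16Q^2r={}&74.366528+31.475232z+0.43664z^2+2.89006z^3\\&+z^4(1.228715+0.031752z-0.004802z^2).\end{aligned}$$
The last bracket exceeds $1$, so positivity is clear for $z\ge0$. For $-2\le z\le0$, the first two terms sum to more than $11$, while $2.9z^3+z^4\ge-7.2$. Again $r>0$.

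Split the interval at $\rho=3$, respectively $\rho=4$. The two integrals of $16Q^2r\,d\rho/\rho$ are less than $7.9$ and $111.2$, respectively $26.1$ and $1001$. On these pieces $Q$ is at least $7.1$ and $10.38$, respectively $13.92$ and $18.12$. Hence
$$\int\frac rk\,dx\le I,\qquad I=0.024,\ \ 0.048. \tag{9}$$

**Initial data.** At $\rho_0$, to four decimals, $(c,k)=(-1.6361,\,3.2226)$, respectively $(-2.7990,\,4.2572)$. Write $\varphi=\pi-\varepsilon$ there.

In the coordinates $(\bar\psi,-3\bar\theta)$, the closure of the region (6) is a quadrilateral with vertices
$$(0,0),\qquad(\psi_0,\kappa\psi_0),\qquad(\psi_0,0.5145),\qquad(0,0.5145).$$
Along a line missing the origin, $\log|Z|$ is a convex function of $\arg Z$. It therefore suffices to evaluate at the three nonzero vertices, which gives
$$0<\varepsilon\le\varepsilon_0,\qquad |Z|\le Z_0,\qquad\log|Z|+\varepsilon/2\le f_0,$$
$$(\varepsilon_0,Z_0,f_0)=(1.102,\ 0.532,\ -0.133),\qquad(1.249,\ 0.515,\ -0.216).$$
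Since $-\sin\varphi\cos\varphi-\frac12\sin^2\varphi\le(\sqrt5-1)/4<0.31$, (8) and (9) imply
$$\pi-\varepsilon_0+B\le\varphi\le\pi+B+I,\qquad |Z|\le Z_0e^{G+I/2}, \tag{10}$$
$$\log|Z|\le f_0+\frac{\varphi-\pi}2+G-\frac B2+0.31I. \tag{11}$$

**Values of $B$ and $G$.** For $Q=q_0+q_1\rho-q_2\rho^2$, a primitive of $\sqrt Q/\rho$ is
$$\sqrt Q+\frac{q_1}{2\sqrt{q_2}}\arcsin\frac{2q_2\rho-q_1}{\sqrt{q_1^2+4q_0q_2}}-\sqrt{q_0}\,\log\frac{2q_0+q_1\rho+2\sqrt{q_0Q}}{\rho}.$$
The following table defines $\rho_1,\rho_2,\rho_3$ and gives $B$ and $G$ to within $2\cdot10^{-4}$.

| | $\rho$ ($m=1$) | $B$ | $G$ | $\rho$ ($m=2$) | $B$ | $G$ |
|---|---|---|---|---|---|---|
| $\rho_1$ | 1.7 | 4.3294 | −0.0879 | 4.3 | 4.4724 | −0.3911 |
| $\rho_2$ | 0.84 | 6.3565 | 0.6734 | 2.6 | 6.5590 | 0.3430 |
| $\rho_3$ | 0.62 | | 1.0807 | 2.25 | | 0.6230 |
| $\rho_*$ | 0.57 | 7.4076 | 1.1995 | 2 | 7.5643 | 0.8689 |

We need three further facts.

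(i) On any subinterval, $G$ is largest at an endpoint. Indeed, the cubic $4\rho QG_\rho=\rho Q_\rho+(2\rho-n)Q$ has negative leading coefficient, is negative at $0$, and is positive at $\rho_0$. It thus has exactly one root in $(0,\rho_0)$.

(ii) We have $\rho Q_\rho/(4Q)\le q_1^2/(32q_2Q(\rho_*))\le0.093,\ 0.129$. Hence $\arctan(c/k)\le0.53,\ 0.57$. It also follows that $G'\ge k/2$ for $\rho_*\le\rho\le\rho_3$.

(iii) We have $c^2+k^2\ge9m$. If $a\le0$, then already $Q\ge9m$. If $a\ge0$, then $c\ge a/2$ and $a^2/4+Q\ge9m-0.0375+\rho/2$.

**Conclusion.** At $z_j$ we have $\varphi=j\pi$ and $\sqrt E=|Z|/3$. At $c_2$ we have $\varphi=5\pi/2+\arctan(c/k)$, and $\sqrt E\le|Z|/3$ by (iii).

The lower phase bound in (10), together with (ii) and the table, gives
$$\rho(z_2)>\rho_1,\qquad\rho(c_2)>\rho_2,\qquad\rho(z_3)>\rho_* .$$
While $a\le0$, we have $B\le(\max k)\log(2\rho_0/n)<2.7$, so $\varphi<2\pi$. Thus $a(z_2)>0$.

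By (10) and (i), $|Z|/3\le0.18$ at $z_1$ and $z_2$, and $|Z|/3\le M_2$ at $c_2$. The same estimate gives $|Z(z_3)|/3\le M_3$ if $\rho(z_3)\ge\rho_3$. Otherwise (11) and (ii) give
$$\log|Z(z_3)|\le f_0+\pi+G(\rho_*)-\tfrac12B(\rho_*)+0.31I\le0.513,\ \ 0.028,$$
and again $|Z(z_3)|/3\le M_3$.

Finally, $E'=2a\bar\theta^2$, so on any interval $E$ is largest at an endpoint. Initially $E<0.05<M_3^2$. All the stated bounds follow. ∎

## 6. Nonlinear comparison

**Lemma 5.** *After $\rho_0$, the solution $\gamma_\infty$ passes through two turning points and reaches a third zero of $\psi$. At that zero, $\rho>\rho_*$ and $|\theta|<\theta_*$.*

*Proof.* Write $(\psi,\theta)=R(\sin\chi,\cos\chi)$. By (6), initially $3\pi/4<\chi<\pi$. Put
$$\alpha=\frac{\tan\theta}\theta,\qquad\beta=\frac{\tan\psi}\psi,\qquad\sigma=\frac\beta\alpha,$$
$$D_\sigma(a)=3\cos^2\chi-a\sin\chi\cos\chi+3m\sigma\sin^2\chi .$$
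Equation (1) becomes
$$\chi'=\alpha D_\sigma(a),\qquad\frac{d\log R}{d\chi}=\Phi(a,\sigma):=\frac{a\cos^2\chi+3(1-m\sigma)\sin\chi\cos\chi}{D_\sigma(a)} .$$
The linear solution with the same initial data obeys these equations with $\alpha=\sigma=1$. Denote its quantities, as functions of $\chi$, by $\bar x,\bar a,\bar R$.

Work on the maximal interval of $\chi\le3\pi$ on which $R\le e^\delta\bar R$ and $\rho\ge\rho_*$. By Lemma 4, $|\psi|,|\theta|\le0.6$ there. Also $|a|\le3$ for $m=1$ and $|a|\le5$ for $m=2$. In particular $D_\sigma$ and $D_1$ are positive for all relevant values of $a$.

**Phase.** We have $0\le\alpha-1\le\theta^2/2$ and $\beta-1\ge\psi^2/3$. Moreover $a\psi\theta^3-3\theta^4\le a^4\psi^4/256$. Therefore
$$R^2\big(\chi'-D_1(a)\big)=(\alpha-1)(3\theta^2-a\psi\theta)+3m(\beta-1)\psi^2\ge\Big(m-\frac{a^4}{512}\Big)\psi^4\ge0 .$$
Scalar comparison gives $x(\chi)\le\bar x(\chi)$. Hence $a\le\bar a$ and $\rho>\rho_*$.

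**Amplitude.** Since $\partial_a\Phi=3\cos^2\chi/D_\sigma^2\ge0$,
$$\frac d{d\chi}\log\frac R{\bar R}\le\Phi(\bar a,\sigma)-\Phi(\bar a,1)=\frac{9m(1-\sigma)\sin\chi\cos\chi}{D_1(\bar a)D_\sigma(\bar a)}. \tag{12}$$
The right side is positive only on the four sectors of width $\pi/4$ beginning at $\chi=\pi,\ 3\pi/2,\ 2\pi,\ 5\pi/2$.

By Lemma 4, $R\le0.18e^\delta$ on the first two sectors and $R\le M_2e^\delta$ on the third. On the fourth, $|\psi|$ is decreasing, so $|\theta|\le|\psi|\le M_2e^\delta/\sqrt m$. Thus $|\psi|,|\theta|\le0.37$ on all four. There
$$\sigma\ge1/1.05,\qquad|1-\sigma|\le|\alpha-\beta|\le\tfrac38|\theta^2-\psi^2| .$$

On the first and third sectors, substitute $\tau=\tan\chi$. On the other two, substitute $\tau=|\cot\chi|$. Then $0\le\tau\le1$, and $(1+\tau^2)D_\sigma(\bar a)$ equals
$$3-\bar a\tau+3m\sigma\tau^2,\qquad\text{respectively}\quad3\tau^2+\bar a\tau+3m\sigma,$$
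with $\sigma\ge1$ in the second case. Since $n/2-\rho_0\le\bar a\le n/2-\rho_*$, both expressions are at least $d$, where $d=2.24$ for $m=1$ and $d=2.11$ for $m=2$. The same holds with $\sigma=1$.

The integral of the right side of (12) over any of the first three sectors is therefore at most
$$\frac{27m}{8d^2}\,(\sup R^2)\int_0^1\frac{\tau(1-\tau^2)}{1+\tau^2}\,d\tau\le C_m\sup R^2,\qquad C_1=0.130,\quad C_2=0.293 .$$
On the fourth sector $\bar a>0$, so the second expression is at least $3(1+\tau^2)$. The contribution of that sector is at most
$$\frac38e^{2\delta}M_2^2\int_0^1\frac{\tau(1-\tau^2)}{(1+\tau^2)^2}\,d\tau\le0.058\,e^{2\delta}M_2^2 .$$
The two integrals in $\tau$ equal $\log2-\frac12$ and $\frac12(1-\log2)$. Altogether,
$$\log(R/\bar R)\le e^{2\delta}\big[2C_m(0.18)^2+(C_m+0.058)M_2^2\big].$$
This is less than $0.035$ for $m=1$ and less than $0.046$ for $m=2$, hence less than $\delta$.

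Both conditions defining our interval thus hold strictly, and the interval extends to $\chi=3\pi$. The turning points occur at $\chi=3\pi/2$ and $5\pi/2$. At $\chi=3\pi$ we have $|\theta|\le e^\delta M_3<\theta_*$. ∎

## 7. The third turning point

**Lemma 6.** *Suppose a solution of (1) has $\psi=0$, $0<|\theta|<\theta_*$ and $\rho>\rho_*$ at some point. Then it has a later turning point.*

*Proof.* Suppose not. After changing signs, $\psi$ and $\theta$ are positive from that point on. Set
$$s=\frac{\sin\psi}{\sin\theta},\qquad L=\frac{\cos\psi}{\cos\theta}.$$
From (1),
$$s'=3L+\frac{3ms^2}L-as,\qquad3(1-u^2)\frac{dL}{du}=aL^2\sin\theta-3(m+1)uL. \tag{13}$$
Let $a_0=n/2-\rho_*$, and choose $a_1$ and $\Lambda$ as follows.

| $m$ | $a_0$ | $a_1$ | $\Lambda(u)$ |
|---|---|---|---|
| 1 | 2.93 | 0.215 | $1.195+0.78u-0.07u^2$ |
| 2 | 4.5 | 0.84 | $1.07+0.64u-0.03u^2$ |

**First barrier: $a<a_0+a_1s$.** This holds initially. At a contact, $a'=\rho_*-a_1s$, so it suffices to show that $s'+s>\rho_*/a_1$ there.

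If $ms^2\le1$, then $L\ge1$, and (13) gives
$$s'+s\ge3-(a_0-1)s+(3m-a_1)s^2\ge3-\frac{(a_0-1)^2}{4(3m-a_1)}>\frac{\rho_*}{a_1}.$$
The last inequality reads $2.665\ldots>2.651\ldots$, respectively $2.406\ldots>2.380\ldots$.

Otherwise $m^{-1/2}\le s\le\rho_*/a_1$, and the arithmetic–geometric mean inequality gives
$$s'+s\ge(6\sqrt m+1-a_0-a_1s)\,s .$$
The right side is concave in $s$. It exceeds $\rho_*/a_1$ at the left endpoint by the previous case, and at the right endpoint because $6\sqrt m>n/2$.

**Second barrier: $L<\Lambda(u)$.** This holds initially because $\sec\theta_*<\Lambda(0)$. The first barrier gives $a\sin\theta\le a_0\sin\theta+a_1u$. Also $L\sin\theta=\sqrt{L^2-1+u^2}$. By (13), it suffices to prove
$$P:=3(1-u^2)\Lambda_u+3(m+1)u\Lambda-a_1u\Lambda^2>a_0\Lambda\sqrt{\Lambda^2-1+u^2}\qquad(0\le u\le1). \tag{14}$$
Clearly $P>0$. The polynomial $\Pi=P^2-a_0^2\Lambda^2(\Lambda^2-1+u^2)$ has the following coefficients, to within $10^{-4}$.

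| $m$ | $1$ | $u$ | $u^2$ | $u^3$ | $u^4$ | $u^5$ | $u^6$ |
|---|---|---|---|---|---|---|---|
| 1 | 0.2282 | 0.4490 | 1.4648 | −3.8381 | 0.6083 | 1.5375 | −0.0951 |
| 2 | 0.3270 | −3.1768 | 12.1882 | −1.6910 | −6.3996 | −0.2352 | 0.2445 |

The absolute values of the remaining coefficients sum to less than $0.002$, respectively $0.03$.

For $m=1$, we have $\Pi(0)>0$. For $0<u\le1$, the arithmetic–geometric mean inequality gives
$$\Pi\ge(0.676u+1.44u^5)+(1.464u^2+0.608u^4)-3.839u^3\ge(1.973+1.886-3.839)u^3>0 .$$

For $m=2$, we have $\Pi\ge0.32-3.18u+12.18u^2-8.36u^3$. On $[0,\frac12]$ this cubic is at least $0.32-3.18u+8u^2>0$. On $[\frac12,1]$ it is concave and positive at both endpoints. This proves (14).

**Contradiction.** By Lemma 1(b), the solution ends at a finite $x_+$ with $J\to0$. Since $L$ is bounded, $\cos^{m+1}\psi=LJ\to0$, so $u\to1$. Lemma 1(d) gives $s\to1$ and $L\to3(m+1)/a(x_+)$. The two barriers then imply
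$$\Lambda(1)\ge\frac{3(m+1)}{a_0+a_1},$$
which contradicts (14) at $u=1$. ∎

*Proof of Proposition 2.* By Lemmas 3, 5 and 6, $\gamma_\infty$ has at least three turning points. They are nondegenerate, so they persist on $\gamma_b$ for all sufficiently large $b$ in the convergent sequence. ∎

This completes the proof of the Theorem.
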